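\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2cm]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumitem}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\MCC}{\mathcal{C}}
\newcommand{\MCD}{\mathcal{D}}
\newcommand{\MCG}{\mathcal{G}}
\newcommand{\MCL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\slope}{\operatorname{sl}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title{On the superadditive pressure and the \(L^q\)-spectra\\ of self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \(\mu\) be a planar self-affine measure whose maps satisfy the strong separation condition and have strongly irreducible, proximal linear parts. For all \(q>1\) sufficiently close to 1 we prove that the \(L^q\)-spectrum of \(\mu\) exists, is analytic, and is given by the zero of a superadditive matrix pressure. Falconer obtained this formula for almost every choice of translations, and its limit as \(q\downarrow1\) is the dimension formula of B\'ar\'any, Hochman and Rapaport. In any dimension, and allowing overlaps, we determine the \(L^q\)-spectrum of the projection of \(\mu\) onto every line in such a range of \(q\), and we prove the multifractal formalism there when the Lyapunov dimension is at most 1. For positive matrices with separated cones we treat projections for all \(q>1\). An example shows that in general the restriction on \(q\) cannot be removed.
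\end{abstract}

\section{Introduction}\label{sec:intro}

Matrix pressure functions have been central to the dimension theory of non-conformal systems since Falconer's work on self-affine sets. Hausdorff dimension is governed by sums of positive powers of singular values. These are submultiplicative, and both their thermodynamic formalism and their geometric meaning are now well developed. In particular, B\'ar\'any, Hochman and Rapaport \cite{BHR19} showed that the expected dimension formula holds for every separated, strongly irreducible, proximal system in the plane.

The regions where a self-affine measure is unusually concentrated are measured by its moments of order \(q>1\). These should be governed by \emph{negative} powers of singular values, that is, by a superadditive pressure. For small negative exponents Rush \cite{Rus23} proved that this pressure is analytic and admits Gibbs-type measures when the cocycle is one-step and 1-typical. Mohammadpour and Varandas \cite{MV25} extended this to fiber-bunched cocycles. For larger negative exponents there can be phase transitions \cite{Rus23,MQ25}; see also \cite{Rus26}. These results concern the pressure on the shift space. The aim of this paper is to prove that it really does compute the moments of the self-affine measure, without any genericity assumption on the maps.

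Throughout, \(d\ge2\), \(\Lambda\) is a finite set with at least two elements, and
\[f_i(x)=A_ix+b_i,\qquad A_i\in\GL_d(\R),\quad \|A_i\|<1,\quad i\in\Lambda.\]
We fix a probability vector \((p_i)_{i\in\Lambda}\) with positive entries. The \textit{self-affine measure} is the probability measure satisfying \(\mu=\sum_i p_i\,f_i\mu\), and \(K\) denotes its support. For a word \(I=i_1\ldots i_n\) we write \(f_I=f_{i_1}\circ\cdots\circ f_{i_n}\), \(A_I=A_{i_1}\cdots A_{i_n}\) and \(p_I=p_{i_1}\cdots p_{i_n}\).

The matrices are \textit{strongly irreducible} if they preserve no finite union of non-zero proper subspaces, and \textit{proximal} if some \(A_I\) has a simple eigenvalue of strictly largest modulus. The \textit{strong separation condition} says that the sets \(f_i(K)\) are disjoint. The system is \textit{exponentially separated} if there is \(c>0\) with \(\|f_I-f_J\|\ge c^n\) for all \(n\) and all distinct \(I,J\in\Lambda^n\), where affine maps are viewed as \(d\times(d+1)\) matrices. This follows from strong separation, but it also allows substantial overlaps.

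Let \(\MCD_r\) be the partition of \(\R^k\) into cubes of side \(r\). The \textit{\(L^q\)-spectrum} of a measure \(\nu\) on \(\R^k\) is
\[\tau(\nu,q):=\lim_{r\to0}\frac{\log\sum_{Q\in\MCD_r}\nu(Q)^q}{\log r},\]
when the limit exists. Let \(\alpha_1(A)\ge\cdots\ge\alpha_d(A)\) be the singular values of \(A\). Put \(\varphi^s=\alpha_1\cdots\alpha_{j-1}\alpha_j^{s-j+1}\) for \(j-1\le s\le j\le d\), and \(\varphi^s=|\det|^{s/d}\) for \(s>d\). For \(q>1\) we define \(D(q)\) and \(T(q)\) as the unique solutions of
\begin{equation}\label{eqn:DT}
\lim_{n\to\infty}\frac1n\log\sum_{|I|=n}p_I^q\,\varphi^{D(q)}(A_I)^{1-q}=0,\qquad
\lim_{n\to\infty}\frac1n\log\sum_{|I|=n}p_I^q\,\|A_I\|^{-T(q)}=0.
\end{equation}
Both sums are supermultiplicative. The second limit is the pressure studied in \cite{Rus23}, for the potential \(q\log p_{x_0}\), the cocycle \(A_{x_0}^*\) and the exponent \(t=-T(q)<0\). Note that
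\[\min\{q-1,T(q)\}=(q-1)\min\{1,D(q)\}.\]
We write \(h=-\sum_ip_i\log p_i\), and \(0<\chi_1\le\cdots\le\chi_d\) for the absolute values of the Lyapunov exponents of the random product \(A_I\). The Lyapunov dimension of \(\mu\) is at most 1 exactly when \(h\le\chi_1\).

Falconer \cite{Fal99} proved that if \(\|A_i\|<1/2\) and \(1<q\le2\), then \(\tau(\mu,q)=(q-1)\min\{d,D(q)\}\) for Lebesgue-almost every choice of translations. Barral and Feng \cite{BF13} developed the multifractal formalism in this almost-everywhere setting. For individual systems, the \(L^q\)-spectrum has been studied mainly for diagonal and box-like maps \cite{FW05,Fra16}, where the answer can be different, and for dominated systems under further hypotheses \cite{BKK}. The results of \cite{BHR19} and their extensions \cite{HR22,Rap24} describe \(\mu\)-typical points, and so correspond to \(q=1\). For self-similar measures on the line, the passage from Hochman's theorem \cite{Hoc14} at \(q=1\) to \(q>1\) was made by Shmerkin \cite{Shm19}. His theorem has been extended to some self-similar measures in \(\R^d\) \cite{CS} and to M\"obius systems on the line \cite{Usu25}. To our knowledge, no corresponding theorem was known for strongly irreducible self-affine measures.

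\subsection{Statement of main theorems}

Our first theorem is an \(L^q\) version of the theorem of B\'ar\'any, Hochman and Rapaport.

\begin{theo}\label{theo:plane}
Let \(d=2\). Suppose that the matrices are strongly irreducible and proximal, and that the strong separation condition holds. Then there exists \(q_0>1\) such that
\[\tau(\mu,q)=(q-1)D(q),\qquad 1<q<q_0.\]
This function is analytic on \((1,q_0)\).
\end{theo}

No domination or bunching is assumed. The ratio \(\tau(\mu,q)/(q-1)\) is a lower bound for the Hausdorff dimension of \(\mu\), and \(D(q)\) tends to the Lyapunov dimension as \(q\downarrow1\). So the dimension formula of \cite{BHR19} for these measures is a limiting case.

Theorem \ref{theo:plane} rests on a projection theorem which holds in all dimensions and has no exceptional directions. For a unit vector \(\theta\) let \(\pi_\theta(x)=\ip\theta x\).

\begin{theo}\label{theo:proj}
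Let \(d\ge2\). Suppose that the matrices are strongly irreducible and proximal, and that the maps are exponentially separated and have no common fixed point. Then there exists \(q_0>1\) such that for every unit vector \(\theta\),
\[\tau(\pi_\theta\mu,q)=(q-1)\min\{1,D(q)\},\qquad 1<q<q_0.\]
The convergence is uniform in \(\theta\).
\end{theo}

When the Lyapunov dimension is at most 1 we also obtain the dimensions of the level sets of the local dimension.

\begin{theo}\label{theo:multifractal}
In the setting of Theorem \ref{theo:proj}, suppose that \(h\le\chi_1\). Let \(\lambda\) be \(\mu\) or any of its projections \(\pi_\theta\mu\), and let \(1<q<q_0\). Then \(\tau(\lambda,q)=T(q)\), the function \(T\) is analytic at \(q\), and for \(\alpha=T'(q)\),
\[\dim_H\left\{x:\lim_{r\to0}\frac{\log\lambda(B(x,r))}{\log r}=\alpha\right\}=q\alpha-T(q).\]
\end{theo}

We do not obtain the Hausdorff dimension of these level sets when \(h>\chi_1\).

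As with the results of \cite{Rus23}, some restriction on the parameter is necessary. In Section \ref{sec:example} we give three maps satisfying the hypotheses of Theorem \ref{theo:plane} such that, for any prescribed \(q>1\), the formula fails for suitable weights. Under the cone condition of Hueter and Lalley \cite{HL95}, but without their bunching and dimension hypotheses, we can treat projections for all \(q>1\). Let \(\MCC_+\) be the set of directions in the closed positive quadrant, and let
\[F(r):=\sup_{\theta\in\MCC_+,\ y\in\R}\pi_\theta\mu(B(y,r)),\qquad \alpha_\infty:=\liminf_{r\to0}\frac{\log F(r)}{\log r}.\]

\begin{theo}\label{theo:allq}
Let \(d=2\). Suppose that the \(A_i\) have positive entries, that the sets of directions \(A_i^*\MCC_+\) are disjoint, and that the strong separation condition holds. Then for every \(q>1\),
\[\lim_{r\to0}\frac{\log\sup_{\theta\in\MCC_+}\sum_{Q\in\MCD_r}\pi_\theta\mu(Q)^q}{\log r}=\min\{q-1,\ T(q),\ q\alpha_\infty\}.\]
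Moreover, \(\tau(\mu,q)=(q-1)D(q)\) whenever \(\min\{q-1,T(q)\}\le q\alpha_\infty\), and in particular whenever \(q(1-\alpha_\infty)\le1\).
\end{theo}

A linear term like \(q\alpha_\infty\) appears in Usuki's theorem on M\"obius systems \cite{Usu25}.

\subsection{Key ideas}

We study the largest moment sum among all projections at a given scale. This is submultiplicative, by an argument going back to Peres and Solomyak \cite{PS00}, so it has an exponent \(\tau_*\). The overall plan is Shmerkin's \cite{Shm19}. If \(\tau_*<q-1\), his inverse theorem shows that averaging over many translates lowers the moment sum by a power of the scale. Overlapping cylinders which separate at a finer scale therefore cannot contribute, and \(\tau_*\) must equal the symbolic value \(T(q)\).

Two obstacles are specific to the affine setting. First, overlapping cylinders are not translates of each other, since they are projections of \(\mu\) in different directions. We linearise, as is done for entropy in \cite{BHR19} and for M\"obius maps in \cite{Usu25}, but the linearisation degenerates near hyperplanes. Secondly, separation can fail completely in special directions, and the worst direction may be one of them. At \(q=1\) both problems can be ignored because they have small probability. For \(q>1\) this is not enough, since the moment sum is itself carried by a set of small probability.

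We overcome this by arranging that each bad event is decided during an initial range of scales, in which its probability is a \emph{fixed} power of the scale. For \(q\) close to 1 this power exceeds \(\tau_*\). Submultiplicativity then carries the gain through all the remaining scales, however short the initial range was. This is what makes \(q_0\) independent of the size of the hypothetical dimension drop, and so gives an exact formula.

\subsection{Organisation}
Section \ref{sec:prelim} collects facts about moment sums and the pressure. In Section \ref{sec:conv} we prove the flattening estimate for convolutions, and in Section \ref{sec:affine} we extend it to averages of projections. Theorem \ref{theo:proj} is proved in Section \ref{sec:proj}, Theorems \ref{theo:plane} and \ref{theo:multifractal} in Section \ref{sec:plane}, and Theorem \ref{theo:allq} in Section \ref{sec:allq}. Section \ref{sec:example} contains the example.

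\section{Preliminaries}\label{sec:prelim}

After conjugating by a homothety we may assume that \(0\in K\) and \(\operatorname{diam}K\le1\). We put \(x_I:=f_I(0)\in f_I(K)\) and
\[a:=\min_i\alpha_d(A_i),\qquad b:=\max_i\alpha_1(A_i),\qquad\kappa:=\frac{\log b}{\log a}\in(0,1].\]
The number \(q>1\) is fixed unless stated otherwise. The constants in \(\lesssim\) and \(\asymp\), and the terms \(o(1)\) as the scale tends to 0, may depend on the system and on fixed parameters. They are uniform in all functionals, words and measures. Balls are closed, and \(E^{(r)}\) is the closed \(r\)-neighbourhood of \(E\).

\subsection{Moment sums}

For a finite measure \(\nu\) on \(\R^k\), of mass \(|\nu|\), let
\[N_r(\nu):=r^{-k}\int\nu(B(x,r))^q\diff x\asymp\sum_{Q\in\MCD_r}\nu(Q)^q.\]
We use the following elementary facts without comment.
\begin{itemize}
\item \(N_r\) is monotone in \(\nu\) and translation invariant. It is unchanged when \(\nu\) and \(r\) are dilated together. It changes by a bounded factor if \(r\) is multiplied by a bounded factor, or if mass is moved by a distance \(O(r)\).
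\item \(N_r^{1/q}\) satisfies Minkowski's inequality. Also \(N_r(\sum\nu_j)\ge\sum N_r(\nu_j)\). The reverse holds up to a constant if each ball of radius \(r\) meets boundedly many of the supports.
\item \(N_r(\nu)\lesssim N_r(\pi_\theta\nu)\lesssim|\nu|^q\). If \(\nu\) is carried by \(n\) cubes of \(\MCD_r\), then \(N_r(\nu)\gtrsim|\nu|^qn^{1-q}\).
\end{itemize}

\begin{lemma}\label{lem:basic}
Let \(\nu=\int\nu_\omega\diff P(\omega)\), where \(P\) is a finite measure and \(\nu_\omega\) is a measure on \(\R\) supported within \(O(r)\) of a point \(y_\omega\). Let \(\bar\nu\) be the image of \(P\) under \(\omega\mapsto y_\omega\). Then for \(r'\le r\),
\[N_{r'}(\nu)\lesssim N_r(\bar\nu)\sup_\omega N_{r'}(\nu_\omega).\]
\end{lemma}

\begin{proof}
Group the \(\omega\) according to the interval \(Q\in\MCD_r\) containing \(y_\omega\). By Minkowski's inequality the group of \(Q\) has moment sum at most \(\bar\nu(Q)^q\sup_\omega N_{r'}(\nu_\omega)\). A ball of radius \(r'\) meets the supports of boundedly many groups.
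\end{proof}

\subsection{Affine functionals}

We identify the functional \(\ell(x)=\ip vx+c\) with \((v,c)\in\R^{d+1}\). Its \textit{slope} is \(\slope(\ell):=|v|\), and its \textit{direction} is the point \(\overline v\) of the projective space \(\BP\). The functional \(\ell f_I\) has linear part \(A_I^*v\).

Fix a non-empty closed set \(\MCC\subseteq\BP\) with \(A_i^*\MCC\subseteq\MCC\) for all \(i\). It will be \(\MCC_+\) in Section \ref{sec:allq}, and \(\BP\) in the proofs of the other theorems. We call \(\ell\) \textit{admissible} if its direction lies in \(\MCC\), and we define
\[M(r):=\sup\{N_r(\ell\mu):\ell\text{ admissible},\ \slope(\ell)=1\}.\]

Let \(\Lambda(\ell,r)\) be the set of words \(I\), minimal for the prefix order, with \(\slope(\ell f_I)\le r\). Every infinite word has exactly one prefix in this set, so
\[\ell\mu=\sum_{I\in\Lambda(\ell,r)}p_I\,(\ell f_I)\mu.\]
Each summand has support of diameter at most \(r\). If \(\slope(\ell)\ge ar\), then \(\slope(\ell f_I)\in[ar,r]\) for all \(I\in\Lambda(\ell,r)\). If \(\slope(\ell)\asymp1\) and \(r\) is small, then for these words
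\begin{equation}\label{eqn:cut}
|I|\asymp\log(1/r),\qquad\|A_I\|\le b^{|I|}=(a^{|I|})^\kappa\lesssim r^\kappa.
\end{equation}

\begin{lemma}\label{lem:submult}
Let \(\nu=\int\ell\mu\diff P(\ell)\), where \(P\) is a finite measure on admissible functionals of slope at least \(ar\). Then
\[N_{rs}(\nu)\lesssim N_r(\nu)M(s),\qquad0<s\le1.\]
Consequently there is \(\tau_*=\tau_*(q)\in[0,q-1]\) with \(M(r)=r^{\tau_*+o(1)}\).
\end{lemma}

\begin{proof}
Decompose each \(\ell\mu\) over \(\Lambda(\ell,r)\) and apply Lemma \ref{lem:basic}. In particular \(M(rs)\lesssim M(r)M(s)\) for \(r,s\le1\). Since \(r^{q-1}\lesssim M(r)\lesssim1\), Fekete's lemma gives the second claim.
\end{proof}

\subsection{The pressure}

By supermultiplicativity, the sums in (\ref{eqn:DT}) are at most 1 for every \(n\). Jensen's inequality gives
\begin{equation}\label{eqn:jensen}
0<T(q)\le(q-1)h/\chi_1.
\end{equation}
If \(d=2\) and strong separation holds, then \(D(q)<2\). Indeed, comparing the areas of small neighbourhoods of \(K\) gives \(\sum_i|\det A_i|<1\), so \(\sum_ip_i^q|\det A_i|^{1-q}>1\) by H\"older's inequality.

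The next bound is essentially due to Falconer \cite{Fal99}.

\begin{lemma}\label{lem:falconer}
If \(D(q)\le d\), then \(N_r(\mu)\ge r^{(q-1)D(q)+o(1)}\). In all cases \(N_r(\pi_\theta\mu)\ge r^{\min\{q-1,T(q)\}+o(1)}\), uniformly in \(\theta\).
\end{lemma}

\begin{proof}
Put \(\psi_r(A):=\prod_i\max\{1,\alpha_i(A)/r\}=\max_{0\le i\le d}r^{-i}\|\wedge^iA\|\). The set \(f_I(K)\) meets \(O(\psi_r(A_I))\) cubes of \(\MCD_r\), so for every \(n\),
\[N_r(\mu)\gtrsim W_n(r):=\sum_{|I|=n}p_I^q\,\psi_r(A_I)^{1-q}.\]
Since \(\psi_{rs}(AB)\le\psi_r(A)\psi_s(B)\), we have \(W_{kn}(r^k)\ge W_n(r)^k\).

Write \(D=D(q)\) and \(j=\lceil D\rceil\). If \(r/2<\alpha_j(A_I)\le r\), then \(\psi_r(A_I)\asymp r^{-D}\varphi^D(A_I)\). Only \(O(n)\) dyadic values of \(r\) occur for words of length \(n\). So one of them, \(r_n\le2b^n\), satisfies \(W_n(r_n)\ge e^{-o(n)}r_n^{(q-1)D}\). Using the scales \(r_n^k\), \(k\in\N\), and then letting \(n\to\infty\), we get the first claim. The second follows from the first and from \(N_r(\pi_\theta\mu)\gtrsim r^{q-1}\).
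\end{proof}

In the rest of this section the matrices are strongly irreducible and proximal. For a unit vector \(v\), let
\[\MCL_{q,u,t}\,g(\overline v):=\sum_ip_i^q\,|\det A_i|^u\,|A_i^*v|^t\,g(\overline{A_i^*v}).\]
We use two classical facts about the Markov operator \(\MCL=\MCL_{1,0,0}\) and its stationary measure \(\eta_0\). By Le Page's theorem \cite[Chapter V]{BL85}, for a small H\"older exponent there is \(\beta<1\) with
\begin{equation}\label{eqn:lepage}
\Big\|\MCL^ng-\int g\diff\eta_0\Big\|\lesssim\beta^n\|g\|
\end{equation}
in the H\"older norm. By Guivarc'h's theorem \cite[Theorem 14.1]{BQ16} there is \(\gamma_0>0\) such that, uniformly over unit vectors \(w\),
\begin{equation}\label{eqn:guivarch}
\eta_0\{\overline v:|\ip vw|\le r|v|\}\lesssim r^{\gamma_0}.
\end{equation}

The following lemma is a version of the results of \cite{Rus23} for Bernoulli weights. We include a proof because we need to vary \(q\) and \(t\) together.

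\begin{lemma}\label{lem:pressure}
There is \(q_1>1\) such that the following hold for \(1<q<q_1\).
\begin{enumerate}[label=(\roman*)]
\item \(T\) is analytic. If \(d=2\) and strong separation holds, then \(D\) is analytic, and it tends to the Lyapunov dimension as \(q\downarrow1\).
\item \(\sum_{I\in\Lambda(\ell,r)}p_I^q\asymp r^{T(q)}\) for all \(r<1\) and all \(\ell\) of slope 1.
\item There is a probability measure \(m\) on \(\Lambda^\N\) with \(m[I]\asymp p_I^q\|A_I\|^{-T(q)}\) for all words \(I\).
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eqn:lepage}) and analytic perturbation theory, for \((q,u,t)\) near \((1,0,0)\) the operator \(\MCL_{q,u,t}\) has an eigenvalue \(e^{P(q,u,t)}\), with \(P\) analytic, and a corresponding eigenfunction \(g\) with values in \([1/2,2]\). Hence \(\MCL_{q,u,t}^n1\asymp e^{nP}\).

For each \(A\) there is a unit vector \(w\) with \(\|A\|\,|\ip vw|\le|A^*v|\le\|A\|\) for all unit \(v\). So for \(|t|\le1/2\), integration over the unit sphere gives
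\begin{equation}\label{eqn:sphere}
\int|A^*v|^t\diff v\asymp\|A\|^t.
\end{equation}
It follows that \(\sum_{|I|=n}p_I^q|\det A_I|^u\|A_I\|^t\asymp e^{nP(q,u,t)}\). By convexity the partial derivatives of \(P\) at \((1,0,0)\) are \(-h\), \(-\sum_i\chi_i\) and \(-\chi_1\).

By (\ref{eqn:jensen}), \(T(q)\) is small for \(q\) near 1, and it solves \(P(q,0,-T)=0\). If \(d=2\) and \(1\le D(q)\le2\), then \(x=(q-1)D(q)\) solves \(P(q,q-1-x,x-2(q-1))=0\). The implicit function theorem shows that both solutions extend analytically through \(q=1\), with derivatives \(h/\chi_1\) and \(1+(h-\chi_1)/\chi_2\) there. The sign of the analytic function \(T(q)-(q-1)\) is constant on some interval \((1,q_1)\), and it decides which solution equals \((q-1)D(q)\). This proves (i).

Now take \((u,t)=(0,-T(q))\). The eigenvalue is 1, so for each unit \(v\),
\[m_v[I]:=p_I^q\,|A_I^*v|^{-T(q)}\,g(\overline{A_I^*v})/g(\overline v)\]
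defines a probability measure on \(\Lambda^\N\). Summing over \(\Lambda(\ell,r)\) gives (ii). By (\ref{eqn:sphere}), \(m=\int m_v\diff v\) satisfies (iii).
\end{proof}

\subsection{Non-concentration estimates}

\begin{lemma}\label{lem:frostman}
If the maps have no common fixed point, there is \(\gamma>0\) such that \(\mu(H^{(r)})\lesssim r^\gamma\) for every affine hyperplane \(H\).
\end{lemma}

\begin{proof}
The affine hull of \(K\) is invariant and is not a point, so it is \(\R^d\) by irreducibility. By compactness there is \(c\in(0,1)\) such that \(\ell\mu(B(y,c))\le1-c\) for all \(y\) and all \(\ell\) of slope 1. Decompose \(\ell\mu\) over \(\Lambda(\ell,r)\). Each piece meeting \(B(y,car)\) is supported in \(B(y,2r)\), and gives at most a proportion \(1-c\) of its mass to \(B(y,car)\). Thus \(\ell\mu(B(y,car))\le(1-c)\,\ell\mu(B(y,2r))\), and we iterate.
\end{proof}

\begin{lemma}\label{lem:directions}
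There are \(\kappa_1,\gamma_1>0\) with the following property. For all small \(s\), all unit vectors \(v,w\), and \(\ell\) with linear part \(v\), the words \(I\in\Lambda(\ell,s)\) with
\[|\ip{A_I^*v}{w}|<s^{\kappa_1}|A_I^*v|\]
have total weight \(\sum p_I\le s^{\gamma_1}\).
\end{lemma}

\begin{proof}
Choose \(\kappa_1>0\) so that \(\beta^n\le s^{2\kappa_1}\) whenever \(a^n\le s\). Take \(g:\BP\to[0,1]\), with Lipschitz constant \(O(s^{-\kappa_1})\), which equals 1 where \(|\ip\cdot w|\le s^{\kappa_1}\) and vanishes where \(|\ip\cdot w|\ge2s^{\kappa_1}\). For such \(n\), (\ref{eqn:lepage}) and (\ref{eqn:guivarch}) give \(\MCL^ng\lesssim s^{\kappa_1\gamma_0}+s^{\kappa_1}\). Every \(I\in\Lambda(\ell,s)\) has \(a^{|I|}\le s\), and we sum over the \(O(\log(1/s))\) possible lengths.
\end{proof}

\section{Flattening under convolution}\label{sec:conv}

In this section and the next we make no irreducibility or separation assumptions. In this section logarithms are to base 2. A \textit{\(2^{-m}\)-measure} is a probability measure on \(2^{-m}\mathbb Z\cap[0,1)\), and \(\|\lambda\|_q^q=\sum_x\lambda(x)^q\). We need the following part of Shmerkin's inverse theorem \cite[Theorem 2.1]{Shm19}.

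\begin{theo}[Shmerkin]\label{theo:inverse}
Given \(q>1\), \(\delta>0\) and \(k_0\in\N\), there are \(k\ge k_0\) and \(\eps>0\) such that the following holds for all large \(L\). Let \(m=kL\), and let \(\lambda,\nu\) be \(2^{-m}\)-measures with \(\|\lambda*\nu\|_q\ge2^{-\eps m}\|\lambda\|_q\). After translating \(\lambda\) by a multiple of \(2^{-m}\), there are a set \(E\subseteq\operatorname{supp}\lambda\) and integers \(R_0,\ldots,R_{L-1}\) such that:
\begin{enumerate}[label=(\roman*)]
\item \(\|\lambda|_E\|_q\ge2^{-\delta m}\|\lambda\|_q\), and \(\lambda(x)\le2\lambda(y)\) for all \(x,y\in E\);
\item each dyadic interval of length \(2^{-sk}\) meeting \(E\) contains exactly \(R_s\) dyadic intervals of length \(2^{-(s+1)k}\) meeting \(E\);
\item the set \(S=\{s:R_s\ge2^{(1-\delta)k}\}\) satisfies \(k|S|\ge-\frac{q}{q-1}\log\|\nu\|_q-\delta m\).
\end{enumerate}
\end{theo}

The next proposition is the analogue of \cite[Theorem 5.1]{Shm19}. We deduce it from Theorem \ref{theo:inverse} using Jensen's inequality, which avoids any differentiability assumption on \(\tau_*\).

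\begin{prop}\label{prop:conv}
Suppose that \(\tau_*<q-1\). For all \(\sigma,C>0\) there is \(\eps>0\) such that the following holds for small \(r\). Let \(\ell\) be admissible with slope in \([a,1]\). Let \(\nu\) be a measure on \([-C,C]\) with \(|\nu|\le1\) and \(\nu(B(y,r))\le r^\sigma\) for all \(y\). Then
\[N_r(\nu*\ell\mu)\le r^{\tau_*+\eps}.\]
\end{prop}

\begin{proof}
If not, there is a sequence of examples with \(r\to0\) and \(N_r(\nu*\ell\mu)\ge r^{\tau_*+o(1)}\). We may assume that \(\sigma<1\). Adding a multiple of Lebesgue measure on \([-C,C]\), we may assume that \(\nu\) is a probability measure with \(\nu(B(y,r))\lesssim r^\sigma\). After a fixed dilation and translations, \(\nu\) and \(\lambda:=\ell\mu\) are supported in \([0,1)\), and \(\slope(\ell)\asymp1\).

Fix a small \(\delta>0\), and take \(k\) from Theorem \ref{theo:inverse} with \(k_0\) large in terms of \(\delta\). Changing \(r\) by a bounded factor, we may assume that \(r=2^{-m}\) with \(m=kL\). Let \(\lambda_m,\nu_m\) be the discretisations at scale \(2^{-m}\). Then
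\[r^{\tau_*+o(1)}\le\|\lambda_m*\nu_m\|_q^q\le\|\lambda_m\|_q^q\le r^{\tau_*-o(1)},\]
so Theorem \ref{theo:inverse} applies far enough along the sequence. We absorb the translation into \(\ell\). Since \(\|\nu_m\|_q^q\lesssim r^{\sigma(q-1)}\), part (iii) gives \(|S|\ge(\sigma-2\delta)L\).

Let \(J\) be a dyadic interval of length \(2^{-sk}\), and let \(J'\) range over its dyadic subintervals of length \(2^{-(s+1)k}\). Writing \(3J\) for the closed concentric interval of three times the length, we have
\begin{equation}\label{eqn:local}
\sum_{J'}\lambda(3J')\lesssim\lambda(3J),\qquad\sum_{J'}\lambda(3J')^q\lesssim M(2^{-k})\,\lambda(3J)^q,
\end{equation}
with constants independent of \(k\). The first bound is clear. For the second, decompose \(\lambda\) over \(\Lambda(\ell,|J|/2)\). The pieces meeting some \(3J'\) are supported in \(3J\), so they have total weight at most \(\lambda(3J)\), and their slopes are comparable to \(|J|\). Minkowski's inequality gives the bound.

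Choose \(x\in E\) uniformly at random, and let \(J_s\) be the dyadic interval of length \(2^{-sk}\) containing it. By (ii), given \(J_s\) the interval \(J_{s+1}\) is uniform among \(R_s\) possibilities. Put
\[c_s:=\mathbb E\log\frac{\lambda(3J_s)}{\lambda(3J_{s+1})}.\]
Jensen's inequality and (\ref{eqn:local}) give
\[c_s\ge\log R_s-O(1),\qquad qc_s-\log R_s\ge-\log M(2^{-k})-O(1).\]
As \(k\) is large, the second inequality shows that \(qc_s-\log R_s\ge(\tau_*-\delta)k\) for every \(s\). The first shows that \(qc_s-\log R_s\ge(q-1-q\delta)k\) for \(s\in S\). On the other hand, the \(c_s\) telescope, and by (i),
\begin{align*}
\sum_{s<L}(qc_s-\log R_s)&\le-q\,\mathbb E\log\lambda_m(x)-\log|E|+O(1)\\
&\le-\log\|\lambda_m|_E\|_q^q+O(1)\le(\tau_*+q\delta+o(1))m.
\end{align*}
Comparing these bounds gives \((q-1-\tau_*-q\delta)(\sigma-2\delta)\le(q+1)\delta\). This is false for small \(\delta\).
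\end{proof}

\section{Flattening for averages of projections}\label{sec:affine}

Let \(\MCG\subset\R^{d+1}\) be the compact set of admissible \(\ell\) with \(\slope(\ell)\in[a,1]\) and \(|\ell(0)|\le1\). For a measure \(\nu\) on \(\MCG\) we write \(\nu\cdot\mu:=\int\ell\mu\diff\nu(\ell)\). For \(\ell\in\MCG\), \(s>0\) and an affine hyperplane \(H\), let
\[\mu_{\ell,s,H}:=\sum\big\{p_I\,(\ell f_I)\mu:\ I\in\Lambda(\ell,s),\ f_I(K)\cap H^{(s)}\ne\emptyset\big\}.\]
The following condition says that the moment sums are not carried by hyperplanes.

\begin{enumerate}[label=(H)]
\item There is \(\eps_0>0\) such that \(N_s(\mu_{\ell,s,H})\le s^{\tau_*+\eps_0}\) for all small \(s\), all \(\ell\in\MCG\) and all \(H\).
\end{enumerate}

\begin{prop}\label{prop:affine}
Suppose that \(\tau_*<q-1\) and that (H) holds. For every \(\sigma>0\) there is \(\eps>0\) such that the following holds for small \(r\). If \(\nu\) is a measure on \(\MCG\) with \(|\nu|\le1\) which gives mass at most \(r^\sigma\) to every ball of radius \(r\), then
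\[N_r(\nu\cdot\mu)\le r^{\tau_*+\eps}.\]
\end{prop}

We first treat measures of small support, for which \(\nu\cdot\mu\) is approximately a sum of convolutions.

\begin{lemma}\label{lem:onestep}
Under the same hypotheses, for every \(\sigma>0\) there is \(\eps>0\) such that the following holds for small \(\delta\). If \(\nu\) is a measure on \(\MCG\) with \(|\nu|\le1\) and support of diameter \(O(\delta)\), which gives mass at most \(\delta^\sigma\) to every ball of radius \(\delta^{1+\kappa}\), then
\[N_{\delta^{1+\kappa}}(\nu\cdot\mu)\le\delta^{(1+\kappa)\tau_*+\eps}.\]
\end{lemma}

\begin{proof}
Put \(\rho=\delta^\kappa\) and fix \(\ell_0\in\operatorname{supp}\nu\). Write \(\ell=\ell_0+\delta u\), and let \(\tilde\nu\) be the image of \(\nu\) under \(\ell\mapsto u\). It has bounded support and gives mass at most \(\delta^\sigma\) to balls of radius \(\rho\). For \(J\in\Lambda(\ell_0,\delta)\) and \(y\in K\), (\ref{eqn:cut}) gives
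\[\ell(f_Jy)=\ell_0(f_Jy)+\delta u(x_J)+O(\delta\rho).\]
Let \(\nu_J\) be the image of \(\tilde\nu\) under \(u\mapsto\delta u(x_J)\). After moving mass by \(O(\delta\rho)\), we may therefore replace \(\nu\cdot\mu\) with
\begin{equation}\label{eqn:linearised}
\sum_{J\in\Lambda(\ell_0,\delta)}p_J\,\nu_J*(\ell_0f_J)\mu.
\end{equation}
The summand indexed by \(J\) is supported within \(O(\delta)\) of \(\ell_0(x_J)\). Set
\[\eta:=\min\Big\{\frac12,\frac{\sigma}{2(d+1)}\Big\},\qquad\omega:=\min\Big\{\frac\sigma4,\frac{\eta\eps_0}{2q}\Big\},\qquad s:=\delta^\eta.\]
Call \(J\) \textit{good} if
\[e(J):=(\tilde\nu\times\tilde\nu)\{(u,u'):|(u-u')(x_J)|\le2\rho\}\le\delta^\omega,\]
and \textit{bad} otherwise.

If \(J\) is good, \(\nu_J\) gives mass at most \(\delta^{\omega/2}\) to balls of radius \(\delta\rho\). Dilating by \(1/\delta\) and applying Proposition \ref{prop:conv} at scale \(\rho\), we get \(N_{\delta\rho}(\nu_J*(\ell_0f_J)\mu)\le\rho^{\tau_*+\eps_1}\) for some \(\eps_1>0\). By Lemma \ref{lem:basic}, the good part of (\ref{eqn:linearised}) has moment sum \(\lesssim M(\delta)\rho^{\tau_*+\eps_1}\), which is small enough.

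By the same lemma, the bad part has moment sum \(\lesssim N_\delta(\lambda_{\mathrm{bad}})M(\rho)\), where
\[\lambda_{\mathrm{bad}}:=\sum_{J\text{ bad}}p_J\,(\ell_0f_J)\mu.\]
We bound \(\lambda_{\mathrm{bad}}\) by a variant of Kaufman's argument \cite{Kau68}. The pairs with \(\|u-u'\|\le6\rho/s\) have measure \(\lesssim s^{-(d+1)}\delta^\sigma\le\delta^{\sigma/2}\). Call the other pairs \textit{distant}. Suppose that \(u-u'=(v,c)\) comes from a distant pair and that \(|(u-u')(x)|\le2\rho\) for some \(x\in K\). Then \(|c|\le|v|+2\rho\), which forces \(|v|\ge2\rho/s\). Thus \(x\) is within \(s\) of the hyperplane \(H_{u,u'}=\{u=u'\}\). It follows that for small \(\delta\) and every bad \(J\),
\[(\tilde\nu\times\tilde\nu)\{(u,u')\text{ distant}:x_J\in H_{u,u'}^{(s)}\}\ge\delta^\omega/2.\]
If \(x_J\in H^{(s)}\), then the prefix of \(J\) in \(\Lambda(\ell_0,s)\) occurs in the sum defining \(\mu_{\ell_0,s,H}\). Hence, as measures,
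\[\lambda_{\mathrm{bad}}\le2\delta^{-\omega}\iint\mu_{\ell_0,s,H_{u,u'}}\diff\tilde\nu(u)\diff\tilde\nu(u'),\]
where the integral is over distant pairs with \(v\ne0\). By Minkowski's inequality, Lemma \ref{lem:submult} and (H),
\[N_\delta(\lambda_{\mathrm{bad}})\lesssim\delta^{-q\omega}s^{\tau_*+\eps_0}M(\delta/s)\le\delta^{\tau_*+\eta\eps_0/2-o(1)}.\]
So the bad part is also small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:affine}]
Choose \(n\) with \((1+\kappa)^{-n}\le\sigma/(4(d+1))\), and put \(\delta_j:=r^{(1+\kappa)^{j-n}}\) for \(0\le j\le n\). Thus \(\delta_{j+1}=\delta_j^{1+\kappa}\) and \(\delta_n=r\). Let \(m_j(\ell)\) be the \(\nu\)-mass of the cube of \(\MCD_{\delta_j}\) containing \(\ell\).

The set where \(m_0\le r^{\sigma/2}\) has mass \(\lesssim\delta_0^{-(d+1)}r^{\sigma/2}\le r^{\sigma/4}\). The corresponding part of \(\nu\cdot\mu\) has moment sum \(\lesssim r^{q\sigma/4}M(r)\).

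Elsewhere \(m_n/m_0\lesssim r^{\sigma/2}\). So, for small \(r\), the remaining points are covered by the sets
\[E_j:=\{\ell:m_{j+1}(\ell)\le r^{\sigma/(3n)}m_j(\ell)\},\qquad0\le j<n.\]
The measure \(\nu|_{E_j}\) is a combination, with weights \(\nu(Q)\), of the measures \(\nu_Q:=\nu|_{E_j\cap Q}/\nu(Q)\) for \(Q\in\MCD_{\delta_j}\). Each \(\nu_Q\) gives mass at most \(r^{\sigma/(3n)}\) to every cube of \(\MCD_{\delta_{j+1}}\). Thus Lemma \ref{lem:onestep} applies to it, with \(\delta=\delta_j\) and exponent \(\sigma/(4n)\). Together with Lemma \ref{lem:submult} this gives, for some \(\eps'>0\),
\[N_r(\nu_Q\cdot\mu)\lesssim N_{\delta_{j+1}}(\nu_Q\cdot\mu)\,M(r/\delta_{j+1})\le\delta_0^{\eps'}r^{\tau_*-o(1)}.\]
Since \(\delta_0\) is a fixed power of \(r\), Minkowski's inequality completes the proof.
\end{proof}

\section{Proof of Theorem \ref{theo:proj}}\label{sec:proj}

We say that a functional \(\ell\) of slope 1 is \textit{\((r,R)\)-separated} if \(\|\ell f_I-\ell f_J\|\ge r^R\) for all distinct \(I,J\in\Lambda(\ell,r)\) of the same length. This depends only on the direction of \(\ell\). Let \(M_R(r)\) be the supremum of \(N_{r^{R+1}}(\ell\mu)\) over such admissible \(\ell\), or 0 if there are none. We introduce two more conditions.

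\begin{enumerate}
\item[(S)] There is \(R\ge1\) such that \(M_R(r)\ge r^{(R+1)\tau_*+o(1)}\).
\item[(Z)] \(\sum_{I\in\Lambda(\ell,r)}p_I^q\le r^{T(q)-o(1)}\), uniformly over admissible \(\ell\) of slope 1.
\end{enumerate}

\begin{prop}\label{prop:main}
If (H), (S) and (Z) hold, then \(\tau_*=\min\{q-1,T(q)\}\).
\end{prop}

\begin{proof}
By Lemma \ref{lem:falconer} it is enough to assume that \(\tau_*<q-1\) and to prove that \(\tau_*\ge T(q)\). Fix \(\sigma>0\), and let \(\ell\) be admissible and \((r,R)\)-separated. Split \(\Lambda(\ell,r)\) into \(O(\log(1/r))\) classes according to length. Split each class into groups according to the interval \(Q=[y_Q,y_Q+r)\in\MCD_r\) containing \(\ell(x_I)\).

Fix a class, and let \(m_Q\) be the total weight of the group of \(Q\). Then \(\sum_Qm_Q^q\lesssim M(r)\). For \(I\) in this group, the functionals
\[\ell_I:=(\ell f_I-y_Q)/r\]
lie in \(\MCG\), and a ball of radius \(r^R\) contains at most one of them. Call \(I\) \textit{light} if \(p_I\le r^\sigma m_Q\), and \textit{heavy} otherwise.

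Proposition \ref{prop:affine} applies at scale \(r^R\) to \(\sum_{I\text{ light}}(p_I/m_Q)\delta_{\ell_I}\). So for some \(\eps=\eps(\sigma)>0\), the light words of the group have moment sum at most \(m_Q^q\,r^{R(\tau_*+\eps)}\) at scale \(r^{R+1}\). There are at most \(r^{-\sigma}\) heavy words in the group. By Minkowski's and H\"older's inequalities, their moment sum is
\[\lesssim\Big(\sum_{I\text{ heavy}}p_I\Big)^qM(r^R)\le r^{-\sigma(q-1)}M(r^R)\sum_{I\text{ heavy}}p_I^q.\]
Within a class the supports of the groups have bounded overlap. Summing over groups and classes, and using (Z), we obtain
\[M_R(r)\le r^{(R+1)\tau_*+R\eps-o(1)}+r^{R\tau_*+T(q)-\sigma(q-1)-o(1)}.\]
By (S), the second exponent must be at most \((R+1)\tau_*+o(1)\). Thus \(\tau_*\ge T(q)-\sigma(q-1)\), and \(\sigma\) was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:proj}]
Take \(\MCC=\BP\). With the constants from Lemmas \ref{lem:pressure}, \ref{lem:frostman} and \ref{lem:directions}, let
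\[q_0:=\min\{q_1,\ 1+\gamma\kappa,\ 1+\gamma_1/2\},\]
and fix \(1<q<q_0\). Condition (Z) holds by Lemma \ref{lem:pressure}(ii).

By (\ref{eqn:cut}), the sets \(f_I(K)\) occurring in \(\mu_{\ell,s,H}\) lie within \(O(s^\kappa)\) of \(H\). Lemma \ref{lem:frostman} then gives
\[N_s(\mu_{\ell,s,H})\lesssim|\mu_{\ell,s,H}|^q\lesssim s^{q\gamma\kappa}.\]
Since \(\tau_*\le q-1<q\gamma\kappa\), condition (H) holds.

It remains to prove (S). Consider all pairs of distinct words \(I,J\) of a common length at most \(1+\log r/\log b\). These include all the pairs in the definition of separation. There is \(C_1\ge1\) such that, for small \(r\), there are at most \(r^{-C_1}\) such pairs, and each satisfies \(\|f_I-f_J\|\ge r^{C_1}\) in operator norm. For each pair there is therefore a unit vector \(w_{I,J}\) such that, if \(\ell\) has linear part \(v\),
\[\|\ell f_I-\ell f_J\|\ge r^{C_1}|\ip v{w_{I,J}}|.\]
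Put \(s:=r^{2C_1/\gamma_1}\), and define \(R\) by \(r^R=r^{C_1}s^{\kappa_1}\). A unit vector \(v\) with \(|\ip v{w_{I,J}}|\ge s^{\kappa_1}\) for all the pairs has an \((r,R)\)-separated direction.

Now let \(\ell\) be any functional of slope 1, and decompose \(\ell\mu\) over \(\Lambda(\ell,s)\). By Lemma \ref{lem:directions}, the words \(U\) for which the direction of \(\ell f_U\) is not \((r,R)\)-separated have total weight at most \(r^{-C_1}s^{\gamma_1}=s^{\gamma_1/2}\). Apply Lemma \ref{lem:basic} to the separated words and Minkowski's inequality to the others, and take the supremum over \(\ell\). This gives
\[M(sr^{R+1})\lesssim M(s)M_R(r)+s^{q\gamma_1/2}M(r^{R+1}).\]
The left side is \(s^{\tau_*}r^{(R+1)\tau_*+o(1)}\). Since \(\tau_*\le q-1<q\gamma_1/2\), the last term is smaller than this by a power of \(r\). Hence (S) holds.

By Proposition \ref{prop:main}, \(N_r(\pi_\theta\mu)\le M(r)\le r^{\min\{q-1,T(q)\}-o(1)}\) for all \(\theta\). Lemma \ref{lem:falconer} gives the matching lower bound.
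\end{proof}

\section{Proofs of Theorems \ref{theo:plane} and \ref{theo:multifractal}}\label{sec:plane}

\subsection{The planar spectrum}

Let \(\Lambda_2(r)\) be the set of minimal words with \(\alpha_2(A_I)\le r\). These words have \(\alpha_2(A_I)\asymp r\) and \(|I|\lesssim\log(1/r)\).

\begin{lemma}\label{lem:plane}
Let \(d=2\), and suppose that strong separation holds. Suppose also that \(\MCC\) contains the direction of a unit vector \(e_I\) with \(|A_Ie_I|=\|A_I\|\), for every word \(I\). Then
\begin{equation}\label{eqn:plane}
N_r(\mu)\le r^{-o(1)}\sum_{I\in\Lambda_2(r)}p_I^q\Big(\frac{\alpha_2(A_I)}{\alpha_1(A_I)}\Big)^{\tau_*}.
\end{equation}
If moreover \(\tau_*=\min\{q-1,T(q)\}\), then \(\tau(\mu,q)=(q-1)D(q)\).
\end{lemma}

\begin{proof}
The longest common prefix \(U\) of two distinct words in \(\Lambda_2(r)\) has \(\alpha_2(A_U)>r\). So the sets \(f_I(K)\), \(I\in\Lambda_2(r)\), are at mutual distance \(\gtrsim r\), and \(N_r(\mu)\lesssim\sum_Ip_I^qN_r(f_I\mu)\). The projection of \(f_I\mu\) onto the direction of \(A_Ie_I\) is a copy of \(\pi_{e_I}\mu\) scaled by \(\alpha_1(A_I)\). Hence \(N_r(f_I\mu)\lesssim M(\alpha_2(A_I)/\alpha_1(A_I))\), which proves (\ref{eqn:plane}).

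Suppose that \(\tau_*=\min\{q-1,T(q)\}\), and write \(D=D(q)\). If \(D\le1\), then \(N_r(\mu)\lesssim M(r)\le r^{(q-1)D-o(1)}\). If \(1<D<2\), then \(\tau_*=q-1\), and
\[(\alpha_2/\alpha_1)^{q-1}=\alpha_2^{(q-1)D}(\varphi^D)^{1-q}.\]
The words in \(\Lambda_2(r)\) have \(O(\log(1/r))\) different lengths, and the sums in (\ref{eqn:DT}) are at most 1. So (\ref{eqn:plane}) again gives \(N_r(\mu)\le r^{(q-1)D-o(1)}\). The reverse inequality is Lemma \ref{lem:falconer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:plane}]
Strong separation implies that the maps are exponentially separated and have no common fixed point. So Theorem \ref{theo:proj} applies, and we may use Lemma \ref{lem:plane} with \(\MCC=\BP\). Analyticity is Lemma \ref{lem:pressure}(i).
\end{proof}

\subsection{The multifractal formalism}

\begin{proof}[Proof of Theorem \ref{theo:multifractal}]
By (\ref{eqn:jensen}), \(T(q)\le q-1\). Theorem \ref{theo:proj}, Lemma \ref{lem:falconer} and the bound \(N_r(\mu)\lesssim N_r(\pi_\theta\mu)\) then give \(N_r(\lambda)=r^{T(q)+o(1)}\). The function \(T\) is analytic by Lemma \ref{lem:pressure}(i).

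Let \(X\) be the level set in the statement, and fix \(\eta>0\). For all small \(r\), a given point of \(X\) lies in a cube \(Q\in\MCD_r\) with \(\lambda(3Q)\ge r^{\alpha+\eta}\). There are at most \(r^{T(q)-q(\alpha+\eta)-o(1)}\) such cubes. Hence \(\dim_HX\le q\alpha-T(q)\).

For the lower bound we use the Gibbs-type measure \(m\) of Lemma \ref{lem:pressure}(iii). Let \(\Pi\) be the coding map on \(\Lambda^\N\), followed by \(\pi_\theta\) if \(\lambda=\pi_\theta\mu\). Let \(\Lambda_1(r)\) be the set of minimal words with \(\|A_I\|\le r\). Applying Lemma \ref{lem:pressure}(iii) at \(q+\xi\) shows that \(\sum_{I\in\Lambda_1(r)}p_I^{q+\xi}\asymp r^{T(q+\xi)}\) for small \(|\xi|\). Thus
\[\sum_{I\in\Lambda_1(r)}m[I]\,p_I^\xi\asymp r^{T(q+\xi)-T(q)}.\]
Call \(I\in\Lambda_1(r)\) \textit{typical} if \(r^{\alpha+\eta}\le p_I\le r^{\alpha-\eta}\). Since \(\alpha=T'(q)\), Markov's inequality with small \(\xi\) of each sign shows that the other words have total \(m\)-mass \(O(r^\eps)\) for some \(\eps>0\).

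A typical word has \(m[I]\lesssim c_rp_I\), where \(c_r:=r^{(q-1)(\alpha-\eta)-T(q)}\), and \(\Pi[I]\) has diameter at most \(r\). Let \(\nu_r\) be the image under \(\Pi\) of \(m\) restricted to the typical cylinders. Then for every Borel set \(E\),
\begin{equation}\label{eqn:compare}
\nu_r(E)\lesssim c_r\,\lambda(E^{(r)}).
\end{equation}
Take \(E=\{x:\lambda(B(x,r))\ge r^{\alpha-2\eta}\}\). Since \(\int\lambda(B(y,2r))^{q-1}\diff\lambda(y)\lesssim N_r(\lambda)\), we have \(\lambda(E^{(r)})\lesssim r^{-(q-1)(\alpha-2\eta)}N_r(\lambda)\). Hence \(\nu_r(E)\le r^{(q-1)\eta-o(1)}\).

By the Borel--Cantelli lemma, for \(m\)-almost every \(\omega\) and all small dyadic \(r\), the prefix of \(\omega\) in \(\Lambda_1(r)\) is typical and
\[r^{\alpha+\eta}\le\lambda(B(\Pi\omega,r))\le r^{\alpha-2\eta}.\]
As \(\eta\) is arbitrary, \(\Pi m\) is carried by \(X\). Now restrict \(m\) to a set of positive measure on which these statements hold for all dyadic \(r\le r_0\), and let \(\nu\) be the image of this restriction. By (\ref{eqn:compare}), for \(\nu\)-almost every \(x\) and small dyadic \(r\),
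\[\nu(B(x,r))\lesssim c_r\,\lambda(B(x,2r))\lesssim r^{q\alpha-T(q)-(q+1)\eta}.\]
The mass distribution principle gives \(\dim_HX\ge q\alpha-T(q)-(q+1)\eta\), and we let \(\eta\to0\).
\end{proof}

\section{Proof of Theorem \ref{theo:allq}}\label{sec:allq}

Take \(\MCC=\MCC_+\), fix \(q>1\), and write \(T=T(q)\). The entries of each \(A_I\) are uniformly comparable to one another, so
\begin{equation}\label{eqn:dominated}
|A_I^*v|\asymp\|A_I\|\,|v|,\qquad\overline v\in\MCC_+.
\end{equation}
Lemma \ref{lem:plane} applies, since \(e_I\) can be taken to be the Perron eigenvector of \(A_I^*A_I\). Lemma \ref{lem:falconer} and the bound \(M(r)\gtrsim F(r)^q\) give \(\tau_*\le\min\{q-1,T,q\alpha_\infty\}\). Suppose that this inequality is strict. We verify (Z), (S) and (H), which contradicts Proposition \ref{prop:main}.

Condition (Z) follows from (\ref{eqn:cut}) and (\ref{eqn:dominated}), because the sums in (\ref{eqn:DT}) are at most 1.

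For (S), let \(I\ne J\) have length \(n\), and let \(v\) be a unit vector with \(\overline v\in\MCC_+\). Let \(j\) be the last position at which the words differ. The directions of \(A_{i_1\ldots i_j}^*v\) and \(A_{j_1\ldots j_j}^*v\), obtained from the first \(j\) letters of \(I\) and \(J\), lie in two different sets \(A_i^*\MCC_+\). So they are a definite distance apart. The remaining common letters act by bi-Lipschitz maps of \(\BP\), and all the vectors involved have length at least \(a^n\). Hence \(|A_I^*v-A_J^*v|\ge c^n\) for some \(c>0\). Thus there is \(R\) such that every admissible \(\ell\) of slope 1 is \((r,R)\)-separated for small \(r\). This proves (S).

For (H), we first note that \(\alpha_1(A_I)\le\alpha_2(A_I)^\kappa\). Since \(\tau_*<T\), (\ref{eqn:plane}) gives
\begin{equation}\label{eqn:gap}
N_s(\mu)\le s^{\tau_*+\kappa(T-\tau_*)-o(1)}\sum_{I\in\Lambda_2(s)}p_I^q\|A_I\|^{-T}\le s^{\tau_*+\kappa(T-\tau_*)-o(1)}.
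\end{equation}
By (\ref{eqn:dominated}), the sets \(f_I(K)\) occurring in \(\mu_{\ell,s,H}\) lie in a tube \(H^{(Cs)}\). Put
\[\zeta:=\min\Big\{\frac12,\frac{\kappa(T-\tau_*)}{2(q-1)}\Big\},\]
and consider the angle between \(H\) and the level lines of \(\ell\).

Suppose that the angle is at most \(s^\zeta\). Then \(\ell(K\cap H^{(Cs)})\) lies in an interval of length \(O(s^\zeta)\). So \(\mu_{\ell,s,H}\) is bounded by the sum of those pieces \(p_I(\ell f_I)\mu\), \(I\in\Lambda(\ell,s^\zeta)\), which meet this interval. They have total weight \(\lesssim F(s^\zeta)\). Therefore
\[N_s(\mu_{\ell,s,H})\lesssim F(s^\zeta)^qM(s^{1-\zeta})\le s^{\tau_*+\zeta(q\alpha_\infty-\tau_*)-o(1)}.\]

Suppose instead that the angle exceeds \(s^\zeta\). For each interval \(Q\in\MCD_s\), the set \(\ell^{-1}(Q)\cap H^{(Cs)}\) meets \(O(s^{-\zeta})\) squares of side \(s\), and each square meets boundedly many of these sets. By H\"older's inequality and (\ref{eqn:gap}),
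\[N_s(\mu_{\ell,s,H})\lesssim s^{-\zeta(q-1)}N_s(\mu)\le s^{\tau_*+\kappa(T-\tau_*)/2-o(1)}.\]

Thus (H) holds, and we conclude that \(\tau_*=\min\{q-1,T,q\alpha_\infty\}\). The statement about \(\tau(\mu,q)\) follows from Lemma \ref{lem:plane}.\qed

\section{An example where the formula fails}\label{sec:example}

Finally we show that \(q_0\) in Theorem \ref{theo:plane} can be forced arbitrarily close to 1 by changing only the weights. The reason is that a strongly irreducible system can contain a carpet which dominates the higher moments.

\begin{prop}\label{prop:example}
Let
\[A_1=A_2=\begin{pmatrix}1/3&0\\0&1/9\end{pmatrix},\qquad A_3=\frac1{20}\begin{pmatrix}2&1\\1&2\end{pmatrix},\]
with \(b_1=(0,0)\), \(b_2=(0,8/9)\) and \(b_3=(3/4,0)\). These maps satisfy the hypotheses of Theorem \ref{theo:plane}. Give them the weights \((p,p,\delta)\), where \(2p+\delta=1\). For each \(q>1\) and all sufficiently small \(\delta>0\),
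\[\limsup_{r\to0}\frac{\log N_r(\mu)}{\log r}<(q-1)D(q).\]
\end{prop}

\begin{proof}
The three images of the unit square are disjoint subsets of it. The matrix \(A_1\) is proximal, and any finite set of lines which it preserves consists of coordinate axes. Since \(A_3\) maps neither axis to an axis, the matrices are strongly irreducible.

For \(I\in\{1,2\}^n\), the sets \(f_{IJ}(K)\) with \(J\in\{1,2\}^n\) all lie in one square of side \(9^{-n}\), and they have total weight \(p^n(2p)^n\). Hence \(N_{9^{-n}}(\mu)\gtrsim(2p^q(2p)^q)^n\). The upper limit in the statement is therefore at most
\[-\frac{\log(2p^q(2p)^q)}{\log9}\xrightarrow[\delta\to0]{}(q-1)\frac{\log2}{\log9}.\]

As all entries are non-negative, \(\|A_I\|\) is at least the product of the upper left entries of its factors. So \(T(q)\ge T_0\), where \(2p^q3^{T_0}+\delta^q10^{T_0}=1\). As \(\delta\to0\) we have \(T_0\to(q-1)\log2/\log3\). Since \((q-1)D(q)\ge\min\{q-1,T_0\}\), the proposition follows.
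\end{proof}

\end{document}
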